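\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
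\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Periodic Schr\"odinger operators on Heisenberg groups]{Periodic Schr\"odinger Operators on Heisenberg Groups: the Bethe--Sommerfeld Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the Heisenberg group of dimension $2n+1$ and let $\Lc=-\sum_a X_a^2-\kappa T^2$ be its standard sub-Laplacian ($\kappa=0$) or one of the associated Riemannian Laplacians ($\kappa>0$). Let $V$ be a smooth real potential which is periodic under an arbitrary lattice of $G$. We prove that the spectrum of $\Lc+V$ contains a half-line and has finitely many gaps. In dimension three this establishes the Bethe--Sommerfeld conjecture for smooth potentials and all left-invariant Riemannian and sub-Riemannian metrics on $G$.
\end{abstract}
\maketitle

\section{Introduction and preliminary results}\label{sec:intro}
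Let $G$ be the Heisenberg group of dimension $2n+1$, that is, $\R^{2n}\times\R$ with the product
\[
(z,t)(z',t')=\bigl(z+z',\,t+t'+\tfrac12\omega(z,z')\bigr),\qquad \omega(z,z')=Jz\cdot z',
\]
where $J$ is the standard symplectic matrix. The vector fields $X_a=\partial_{z_a}+\frac12(Jz)_a\partial_t$, $1\le a\le 2n$, and $T=\partial_t$ are left-invariant. For $\kappa\geq0$ put
\[
\Lc=-\sum_{a=1}^{2n}X_a^2-\kappa T^2 .
\]
This is the sub-Laplacian if $\kappa=0$, and the Laplacian of a left-invariant Riemannian metric if $\kappa>0$. Given a lattice $\Gamma$ in $G$, we call a function $V$ \emph{periodic} if $V(\gamma g)=V(g)$ for all $\gamma\in\Gamma$ and $g\in G$. For a smooth real periodic $V$ we consider the self-adjoint operator $H=\Lc+V$ on $L^2(G)$.

We prove that the spectrum $\sigma(H)$ contains a half-line and has finitely many gaps, whatever $\Gamma$ and $V$ may be. The same assertion for $-\Delta+V$ on $\R^d$, $d\ge2$, is the classical Bethe--Sommerfeld conjecture. It was proved by Popov and Skriganov~\cite{PoS} and by Dahlberg and Trubowitz~\cite{DT} for $d=2$, by Skriganov~\cite{Sk} for $d=3$, by Helffer and Mohamed~\cite{HM} for $d=4$, and by Parnovski~\cite{P} for smooth potentials and all lattices in every dimension; see also~\cite{Ve,PS}. Some restriction on the principal part is needed, since Ammari, Gao and Qiu~\cite{AGQ} have recently constructed periodic divergence form operators on $\R^2$ with infinitely many gaps.

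Much less is known when the group of periods is not abelian (see the survey~\cite{Ku}). Sunada~\cite{Su} and Br\"uning and Sunada~\cite{BS} showed that, if the group has the Kadison property, then the gaps of a periodic elliptic operator can accumulate only at infinity. The question whether they are finite in number appears in Marcolli and Mathai~\cite{MM}, whose main examples are hyperbolic spaces, as the generalized Bethe--Sommerfeld conjecture. A Floquet--Bloch theory for nilpotent groups has been developed by Katsuda~\cite{Ka}, with applications to heat kernels and closed geodesics. To our knowledge, however, the finiteness of the number of gaps for general smooth potentials was not known on any non-abelian simply connected nilpotent Lie group. The Euclidean proofs rest on the Bloch eigenvalues and on the geometry of the dual lattice. Here $\Gamma$ is not of type~I, and decomposing along its centre produces an infinite system of coupled Landau Hamiltonians, in general with irrational flux.

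Our argument uses the density of states $\Nc(E,\theta)$ of this system, as a function of the central quasi-momentum $\theta$. It is defined in the rest of this section. In Section~\ref{sec:gap} we show that $\Nc(E,\cdot)$ is constant when $E$ lies in a gap (Theorem~\ref{thm:const}). In Section~\ref{sec:dec} we restrict $\theta$ to an interval $[E^{-2\beta},E^{-\beta}]$ and split $\Nc(E,\theta)$ into three terms. The first comes from the lowest central frequency. It is an explicit sawtooth function, the one responsible for the de Haas--van Alphen effect, and its variation is of order $E^n\log E$. The other two depend on $V$ in a way that we do not attempt to compute. In Section~\ref{sec:var} we prove that they are close to functions whose variation is $o(E^n\log E)$ (Theorem~\ref{thm:var}), by combining a formula of St\v{r}eda type with the divisor bound. They therefore cannot cancel the sawtooth, and this gives the main result (Theorem~\ref{thm:main}) in Section~\ref{sec:main}.

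\subsection{Preliminaries}
The lattice $\Gamma$ meets the centre of $G$ in an infinite cyclic group and projects onto a lattice $\Lambda$ of $\R^{2n}$ (cf.~\cite[Chapter 5]{CG}). A dilation $(z,t)\mapsto(rz,r^2t)$ turns $H$ into a positive multiple of an operator of the same form. We may therefore suppose that this cyclic group is generated by $\gamma_0=(0,2\pi)$. Then $\omega(\Lambda,\Lambda)\subseteq2\pi\Z$, and $F\times[0,2\pi)$ is a fundamental domain for $\Gamma$ if $F$ is a fundamental parallelepiped for $\Lambda$. After subtracting a constant, we may also suppose that $V$ has mean zero on $\Gamma\backslash G$.

The constants $C,c>0$, and those implied by $O$, $o$ and $\asymp$, may depend on $n,\kappa,\Gamma,V$. We write $\jap{x}=(1+\abs{x}^2)^{1/2}$. Expand
\[
V=\sum_{j\in\Z}V_j(z)e^{ijt},\qquad X_aV=\sum_{j\in\Z}V_{j,a}(z)e^{ijt}.
\]
Each term is periodic, and
\begin{equation}\label{eq:decay}
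\norm{V_j}_\infty+\norm{V_{j,a}}_\infty\le C_N\jap{j}^{-N}\qquad\text{for every }N.
\end{equation}

Take the Fourier transform in $t$ and write the dual variable as $\lambda=m+\theta$, with $m\in\Z$ and $0<\theta<1$. Then $H$ becomes the direct integral of the operators
\[
H_\theta=\Lc_\theta+V\qquad\text{on}\qquad\mathcal H=\bigoplus_{m\in\Z}L^2(\R^{2n}).
\]
Here $V$ is the matrix $(V_{m-m'})$, we regard $\lambda$ as a diagonal operator, and
\[
\Lc_\theta=\sum_a\Pi_a^2+\kappa\lambda^2,\qquad \Pi_a=-i\partial_{z_a}+\tfrac{\lambda}{2}(Jz)_a .
\]
The commutation relations are
\begin{equation}\label{eq:ccr}
[z_a,\Pi_b]=i\delta_{ab},\qquad[\Pi_a,\Pi_b]=i\lambda J_{ab},\qquad[\Pi_a,V]=-i(V_{m-m',a}).
\end{equation}

A \emph{level} is a pair of integers $\alpha=(m,k)$ with $k\geq0$, and we always write $q=2k+n$. The spectral decomposition of $\Lc_\theta$ is (cf.~\cite{Th})
\[
\Lc_\theta=\sum_\alpha e_\alpha P_\alpha,\qquad e_\alpha=e_\alpha(\theta)=q\abs\lambda+\kappa\lambda^2 .
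\]
The projection $P_\alpha$ acts on the $m$-th summand of $\mathcal H$, with kernel
\begin{equation}\label{eq:kernel}
e^{i\lambda\omega(z,z')/2}\,\Phi_\alpha(z-z'),\qquad
\Phi_\alpha(y)=\Bigl(\frac{\abs\lambda}{2\pi}\Bigr)^nL_k^{n-1}\Bigl(\frac{\abs\lambda\abs y^2}{2}\Bigr)e^{-\abs\lambda\abs y^2/4},
\end{equation}
where $L_k^{n-1}$ is a Laguerre polynomial.

An element $(\zeta,s)\in\Gamma$ acts on $\mathcal H$ by $u_m(z)\mapsto e^{i\lambda(s+\omega(\zeta,z)/2)}u_m(z+\zeta)$. Let $\Mc_\theta$ be the von Neumann algebra of all bounded operators commuting with this action. It contains $V$ and the $P_\alpha$, and carries the faithful normal semifinite trace
\[
\tau(A)=\abs F^{-1}\operatorname{Tr}(\one_FA\one_F)
\]
(cf.~\cite{At,MM}). We put $\norm A_2^2=\tau(A^*A)$. By~\eqref{eq:kernel},
\begin{equation}\label{eq:dim}
d_\alpha=d_\alpha(\theta):=\tau(P_\alpha)=\Bigl(\frac{\abs\lambda}{2\pi}\Bigr)^n\binom{k+n-1}{k}\asymp\abs\lambda^nq^{n-1}.
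\end{equation}

\begin{definition}
If $A$ is self-adjoint, bounded below and affiliated with $\Mc_\theta$, we set $\nu(A)=\tau(\one_{(-\infty,0)}(A))$. The \emph{density of states} is $\Nc(E,\theta)=\nu(H_\theta-E)$.
\end{definition}

The same notation is used for operators acting on the range of a projection of $\Mc_\theta$. By the variational principle (cf.~\cite{ES}), $\nu(A)$ is the supremum of $\tau(p)$ over the projections $p\in\Mc_\theta$ such that $\Ran p\subseteq\Dom(A)$ and $pAp\le-\varepsilon p$ for some $\varepsilon>0$. We shall use the following standard consequences freely.

\begin{lemma}\label{lem:nu}
Let $A,B$ be as in the definition.
\begin{itemize}
\item[(i)] If $\Dom(B)\subseteq\Dom(A)$ and $A\le B$, then $\nu(B)\le\nu(A)$.
\item[(ii)] If $A$ is bounded and $S\in\Mc_\theta$ is invertible, then $\nu(S^*AS)=\nu(A)$.
\item[(iii)] If $B$ is bounded and $B=pBp$ for a projection $p\in\Mc_\theta$, then $\nu(A+B)\le\nu(A)+\tau(p)$.
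\end{itemize}
\end{lemma}

\section{The density of states in a gap}\label{sec:gap}
The following theorem is a form of gap labelling for the discrete Heisenberg group (compare~\cite{AP}). We give a direct proof, which does not use $K$-theory.

\begin{theorem}\label{thm:const}
If $E\in\R\setminus\sigma(H)$, then there is $\Nc_E\in\abs F^{-1}\Z$ such that $\Nc(E,\theta)=\Nc_E$ for almost every $\theta$.
\end{theorem}

We first recall a kernel estimate, obtained by the method of Cheeger, Gromov and Taylor~\cite{CGT}. Let $\operatorname{dist}$ be the control distance of $\Lc$. Its balls have polynomial volume growth, and $\operatorname{dist}(g,\gamma_0^jg)\ge c\abs j^{1/2}$ for $j\in\Z$.

\begin{lemma}\label{lem:ker}
If $\phi\in C_c^\infty(\R)$, then $\phi(H)$ has a smooth kernel $\Kc$, and $\abs{\Kc(g,g')}\le C_{N,\phi}\jap{\operatorname{dist}(g,g')}^{-N}$ for every $N$.
\end{lemma}

\begin{proof}
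Put $H_1=H+\norm V_\infty+1$, so that $\phi(H)=\psi(\sqrt{H_1})$ for an even $\psi\in C_c^\infty(\R)$. The operators $\cos(s\sqrt{H_1})$ have propagation speed at most one (cf.~\cite{Si}). By Fourier inversion,
\[
\norm{\one_{B(g,1)}\,\phi(H)\,\one_{B(g',1)}}\le C_{N,\phi}\jap{\operatorname{dist}(g,g')}^{-N},
\]
and the same holds for $H^l\phi(H)H^{l'}$. The subelliptic estimates and the Sobolev embedding give $\abs{u(g)}\le C\sum_{l\le l_0}\norm{H^lu}_{L^2(B(g,1))}$ for some $l_0$, and similar bounds for the left-invariant derivatives of $u$. The constants are independent of $g$ because $\Gamma\backslash G$ is compact. It remains to apply these bounds in both variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Since $E\notin\sigma(H)$, the projection $\one_{(-\infty,E)}(H)$ equals $\phi(H)$ for some $\phi\in C_c^\infty(\R)$. Let $\Kc$ be its kernel. Identify $\mathcal H$, through $(u_m)\mapsto\sum_m u_m(z)e^{i\lambda t}$, with a space of functions on $G$ satisfying $u(\gamma_0g)=e^{2\pi i\theta}u(g)$. The fibres of $\phi(H)$ then have kernels $\sum_je^{2\pi ij\theta}\Kc(g,\gamma_0^jg')$. Hence $\Nc(E,\theta)$ coincides almost everywhere with
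\[
\widetilde\Nc(\theta)=\frac1{\abs F}\sum_{j\in\Z}e^{2\pi ij\theta}\int_{F\times[0,2\pi)}\Kc(g,\gamma_0^jg)\,dg .
\]
By Lemma~\ref{lem:ker}, $\widetilde\Nc$ is a smooth $1$-periodic function on $\R$.

Let $\theta=l/r$ with integers $l$ and $r\geq1$, and let $\Gamma_r\subseteq\Gamma$ be the preimage of $r\Lambda$. The commutators of $\Gamma_r$ are powers of $\gamma_0^{r^2}$. Thus the character $\gamma_0^j\mapsto e^{2\pi ij\theta}$ extends to $\Gamma_r$, and its extensions $\chi$ form a coset of the torus dual to $r\Lambda$. For each of them, $\sum_{\gamma\in\Gamma_r}\chi(\gamma)\Kc(g,\gamma g')$ is the continuous kernel of an orthogonal projection on the space of locally square integrable functions with $u(\gamma g)=\chi(\gamma)u(g)$. The rank of this projection is
\[
\sum_{\gamma\in\Gamma_r}\chi(\gamma)\int_{rF\times[0,2\pi)}\Kc(g,\gamma g)\,dg .
\]
This integer is continuous in $\chi$, so it is equal to its mean over $\chi$. Only the powers of $\gamma_0$ contribute to the mean, and we obtain
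\begin{equation}\label{eq:int}
r^{2n}\abs F\,\widetilde\Nc(l/r)\in\Z .
\end{equation}

Consider the finite difference of $\widetilde\Nc$ of order $2n+1$ and step $1/r$ at the point $l/r$. It is $O(r^{-2n-1})$ uniformly in $l$, and it belongs to $r^{-2n}\abs F^{-1}\Z$. So it vanishes for large $r$. Multiplying by $r^{2n+1}$ and letting $r\to\infty$, we find $\widetilde\Nc^{(2n+1)}=0$. A periodic polynomial is constant, and~\eqref{eq:int} with $r=1$ shows that the constant lies in $\abs F^{-1}\Z$.
\end{proof}

\section{Decoupling of the central frequencies}\label{sec:dec}
In this section and the next, $E$ is a large real number, which need not lie in a gap. We fix $\beta=1/250$ and put
\[
\theta_0=E^{-2\beta},\quad\theta_1=E^{-\beta},\quad I=[\theta_0,\theta_1],\quad M=E^{4\beta},\quad\Omega=E^{9\beta},\quad\delta=\delta(\theta)=\frac{\theta^2}{E}.
\]
We always take $\theta\in I$, so that $M\ge\theta^{-2}$, and all estimates are uniform in $\theta$.

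Let $Q$ be the sum of the $P_\alpha$ with $\abs m\le E^3$ and $k\le E^3$. The remaining levels satisfy $e_\alpha\ge E^2$. Write $Q=Q^0+Q^++Q^-$, according as $m=0$, $m>0$ or $m<0$. Let
\[
U=\sum_{\abs j\le M}V_j(z)e^{ijt},
\]
so that $\norm{V-U}\le CE^{-2}$ by~\eqref{eq:decay}. Let $U^\pm$ be the compression of $U$ to the summands with $\pm m>M$. Finally, we introduce weights which do not depend on $\theta$:
\[
w_\alpha=\frac{\abs m}{q\abs m+\kappa m^2+E}\quad(m\neq0),\qquad W=\sum_{P_\alpha\le Q^++Q^-}w_\alpha^{1/2}P_\alpha .
\]
Note that $w_\alpha\le\min(1,\abs m/E)$.

\begin{definition}
We denote by $K^\pm$ the bounded operator $W(\Lc_\theta-E+U^\pm)W$ on $\Ran Q^\pm$, and we set
\[
\Sc(E,\theta)=\sum_{k\colon q\theta+\kappa\theta^2<E}d_{(0,k)}(\theta).
\]
\end{definition}

Thus $\Sc$ is the contribution of the summand $m=0$ to the density of states of $\Lc_\theta$. Its jumps in $\theta$ are spaced by about $2\delta$. The weights are chosen so that the spectrum of $K^\pm$ near zero moves with speed of order one as $\theta$ varies.

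\begin{proposition}\label{prop:dec}
For large $E$ and all $\theta\in I$,
\begin{align*}
\Nc(E,\theta)&\le\Sc(E+\theta^2,\theta)+\nu(K^+-\delta)+\nu(K^--\delta)+\theta_0E^{n-1},\\
\Nc(E,\theta)&\ge\Sc(E-\theta^2,\theta)+\nu(K^++\delta)+\nu(K^-+\delta)-\theta_0E^{n-1}.
\end{align*}
\end{proposition}

The proof depends on the following lemma, which expresses the fact that $V$ averages out along large cyclotron orbits.

\begin{lemma}\label{lem:HS}
For any two levels $\alpha=(m,k)$ and $\alpha'=(m',k')$,
\[
\norm{P_\alpha VP_{\alpha'}}_2^2\le C\,(d_\alpha d_{\alpha'})^{1/2}\Bigl(\frac{\abs{\lambda\lambda'}}{qq'}\Bigr)^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $j=m-m'$ and $v_j=V_j(z)e^{ijt}$. By~\eqref{eq:kernel},
\[
\norm{P_\alpha VP_{\alpha'}}_2^2=\tau(P_\alpha VP_{\alpha'}V)=\int_{\R^{2n}}\Phi_\alpha(y)\Phi_{\alpha'}(y)\,\mathcal C_j(y)\,dy,
\]
where
\[
\mathcal C_j(y)=\frac1{\abs F}\int_Fe^{ij\omega(z,y)/2}V_j(z+y)\overline{V_j(z)}\,dz=\frac1{2\pi\abs F}\int_{\Gamma\backslash G}v_j\bigl(g(y,0)\bigr)\overline{v_j(g)}\,dg .
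\]
Applying $X_a$ to $g\mapsto v_j(g(y,0))$ gives $(X_av_j-ij(Jy)_av_j)(g(y,0))$. An integration by parts on $\Gamma\backslash G$ then shows that $\abs j\abs y\abs{\mathcal C_j(y)}\le C$. Since the $\mathcal C_j$ are uniformly bounded, $\abs{\mathcal C_j(y)}\le C\abs y^{-1/2}$ for $j\ne0$.

The function $V_0$ is $\Lambda$-periodic with mean zero. Hence $\mathcal C_0(y)=\sum_{\xi}\abs{\widehat V_0(\xi)}^2e^{i\xi\cdot y}$, where $\xi$ runs over the nonzero points of the dual lattice, and the spherical means of $\mathcal C_0$ are $O(\abs y^{-1/2})$. The functions $\Phi_\alpha$ are radial, so by the Cauchy--Schwarz inequality it suffices in both cases to prove that
\begin{equation}\label{eq:lag}
\int\Phi_\alpha(y)^2\abs y^{-1/2}\,dy\le C\abs\lambda^{n+1/4}q^{n-5/4}.
\end{equation}
The left-hand side is a constant times $\abs\lambda^{n+1/4}\int_0^\infty L_k^{n-1}(x)^2x^{n-5/4}e^{-x}\,dx$. The generating function of the Laguerre polynomials gives $L_k^{n-1}=\sum_{l=0}^k\binom{l-3/4}{l}L_{k-l}^{n-5/4}$. By orthogonality, the last integral equals
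\[
\sum_{l=0}^k\binom{l-3/4}{l}^2\,\frac{\Gamma(k-l+n-\frac14)}{(k-l)!}\le C\sum_{l=0}^k(1+l)^{-3/2}(1+k-l)^{n-5/4}\le Cq^{n-5/4},
\]
where $\Gamma(\cdot)$ is Euler's function. This proves~\eqref{eq:lag}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
Let $A_0=(\Lc_\theta-E)Q$ and $A=A_0+QUQ$, acting on $\Ran Q$. On $\Ran(1-Q)$ we have $\Lc_\theta\ge E^2$, and
\[
QV(1-Q)+(1-Q)VQ\ge-CE^{-2}Q-\tfrac12E^2(1-Q).
\]
Hence, with $\varepsilon=CE^{-2}$, we have $H_\theta-E\ge(A-\varepsilon)\oplus0$ and $Q(H_\theta-E)Q\le A+\varepsilon$. The variational principle yields
\begin{equation}\label{eq:trunc}
\nu(A+\varepsilon)\le\Nc(E,\theta)\le\nu(A-\varepsilon).
\end{equation}

Denote by $Q_r$ the part of $Q$ with $\abs m\le r$, and write
\[
A=A^\flat+U^\sharp,\qquad A^\flat=A_0+Q(U^++U^-)Q .
\]
Since $U$ changes $m$ by at most $M$, we have $U^\sharp=Q_{2M}U^\sharp Q_{2M}$. Split $Q_{2M}=p+p'$, where $p$ collects the levels with $\abs{e_\alpha-E}\le\Omega$, and set
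\[
B=-A_0^{-1}p'\,U^\sharp\bigl(p+\tfrac12p'\bigr),
\]
the inverse being taken on $\Ran p'$. Then $\norm B\le C/\Omega$, $\norm{A_0B}\le C$ and $A_0B+B^*A_0=pU^\sharp p-U^\sharp$. In particular $1+B$ is invertible, and
\begin{equation}\label{eq:congr}
(1+B)^*A(1+B)=A^\flat+pU^\sharp p+Y,
\end{equation}
where $Y=B^*A_0B+Q(B^*U+UB+B^*UB)Q$. This operator satisfies $Y=Q_{3M}YQ_{3M}$ and $\norm Y\le C/\Omega$.

For each $m$, the projection $p$ contains at most $1+\Omega/\abs\lambda$ levels, so it contains at most $CM\Omega$ levels in all. Each of them has $q\abs\lambda\asymp E$, and hence $d_\alpha\le CME^{n-1}$ and $\abs\lambda/q\le CM^2/E$. Every block $P_\alpha U^\sharp P_{\alpha'}$ is either $0$ or $P_\alpha VP_{\alpha'}$. Lemma~\ref{lem:HS} therefore gives
\[
\norm{pU^\sharp p}_2^2\le CM^{7/2}\Omega^2E^{n-5/4}.
\]
Let $p''$ be the spectral projection of $pU^\sharp p$ for $\{\abs x>1/\Omega\}$. By Chebyshev's inequality,
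\begin{equation}\label{eq:rank}
\tau(p'')\le CM^{7/2}\Omega^4E^{n-5/4}=CE^{-1/20}E^{n-1}\le\theta_0E^{n-1}.
\end{equation}

By~\eqref{eq:congr}, both operators $(1+B)^*(A\pm\varepsilon)(1+B)$ differ from $A^\flat+p''U^\sharp p''$ by a self-adjoint operator lying between $-\Theta_0$ and $\Theta_0$, where $\Theta_0=C\Omega^{-1}Q_{3M}+CE^{-2}Q$. We claim that, for large $E$,
\[
\Theta_0\le\Theta:=\theta^2Q^0+\delta W^{-2}(Q^++Q^-).
\]
Indeed $\theta^2\ge E^{-4\beta}$. If $0<\abs m\le3M$, then $\delta/w_\alpha\ge\theta^2/\abs m\ge E^{-8\beta}/3$. For all $m\ne0$ we have $\delta/w_\alpha\ge\delta\ge E^{-1-4\beta}$. This proves the claim.

Now~\eqref{eq:trunc}, \eqref{eq:rank} and Lemma~\ref{lem:nu} give
\[
\nu(A^\flat+\Theta)-\theta_0E^{n-1}\le\Nc(E,\theta)\le\nu(A^\flat-\Theta)+\theta_0E^{n-1}.
\]
The operators $A^\flat$ and $\Theta$ commute with $Q^0$, $Q^+$ and $Q^-$. On $\Ran Q^0$ they are $\Lc_\theta-E$ and $\theta^2$. On $\Ran Q^\pm$ they become $K^\pm$ and $\delta$ after multiplication by $W$ on both sides. The proposition follows from Lemma~\ref{lem:nu}~(ii).
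\end{proof}

\section{Variation with the quasi-momentum}\label{sec:var}
We fix one of the two signs and write $K=K^\pm$. In this section the levels considered are those contained in $Q^\pm$, and functions of $K$ are taken on $\Ran Q^\pm$. Our goal is the following theorem.

\begin{theorem}\label{thm:var}
There are a function $\Gc^\pm\in C^1(I)$ and a Borel function $\Ec^\pm\geq0$ on $I$ such that
\[
\abs{\nu(K+s\delta)-\Gc^\pm(\theta)}\le\Ec^\pm(\theta)\qquad(\theta\in I,\ \abs s\le1),
\]
and, as $E\to\infty$,
\[
\int_I\Bigl(\abs{(\Gc^\pm)'}+\frac{\Ec^\pm}{\delta}\Bigr)\,d\theta=o(E^n\log E).
\]
\end{theorem}

\begin{remark}
The algebra $\Mc_\theta$ changes with $\theta$, so the usual formula for the derivative of $\tau(f(K))$ does not apply. The corrections are of the kind found by St\v{r}eda~\cite{St}, and can be computed with the It\^o derivative of Bellissard and Rammal~\cite{RB} (see also~\cite{ST}), which is the operation $\partial_0$ below. We use a modification $D$ of it, based on the guiding centre, which annihilates all the $P_\alpha$. The corrections then involve only commutators with the potential, and these are small. The bound on $\Ec^\pm$ is an estimate of Wegner type~\cite{We}, with $\theta$ in the role of the random parameter.
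\end{remark}

We work on the finitely many summands of $\mathcal H$ with $1\le\pm m\le E^3$. Let $\Ac$ be the algebra of families $A=(A_\theta)_{\theta\in I}$, $A_\theta\in\Mc_\theta$, whose matrix kernels are smooth in $(\theta,z,z')$, each derivative being $O(\jap z^l\jap{z-z'}^{-N})$ for some $l$ and all $N$ (no uniformity in $E$ is required here). It contains the $P_\alpha$. It is stable under commutation with $z_a$ and under multiplication on either side by $\lambda^{-1}$, $\Pi_a$ and $U^\pm$. Its elements preserve the Schwartz space, on which the identities below are understood. They are $\tau$-integrable, since $(\Lc_\theta+1)^{-n-1}$ is, and
\begin{equation}\label{eq:diag}
\tau(A)=\frac1{\abs F}\int_F\operatorname{tr}A(z,z)\,dz .
\end{equation}

For vectors of operators put $\omega(A,B)=\sum_{a,b}J_{ab}A_bB_a$. The cyclotron radius and the guiding centre are
\[
\rho=-\lambda^{-1}J\Pi,\qquad R=z-\rho .
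\]
The components of $R$ generate the left translations, so they commute with $\Pi$, $\rho$ and $P_\alpha$. By~\eqref{eq:ccr},
\begin{equation}\label{eq:rho}
[z_a,\rho_b]=[\rho_a,\rho_b]=i\lambda^{-1}J_{ab},\qquad\omega(\rho,\rho)=-in\lambda^{-1}.
\end{equation}
For $A\in\Ac$, and also for $A=U^\pm$, define
\begin{equation}\label{eq:D}
DA=\partial_\theta A+\tfrac i2\,\omega(R,[z,A])+\tfrac i2\,\omega([R,A],\rho).
\end{equation}

\begin{lemma}\label{lem:D}
The operation $D$ has the following properties.
\begin{itemize}
\item[(i)] $D(AB)=(DA)B+A(DB)+\frac i2\omega([R,A],[R,B])$.
\item[(ii)] $DP_\alpha=0$.
\item[(iii)] If $A\in\Ac$, then $DA\in\Ac$ and $\frac{d}{d\theta}\tau(A)=\tau(DA)+n\,\tau(\lambda^{-1}A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S=(2\lambda)^{-1}(z\cdot\partial_z+n)$. Since $z\cdot\partial_z=iz\cdot\Pi=-i\lambda\,\omega(z,\rho)$, formula~\eqref{eq:rho} gives $S=-\frac i2\omega(R,\rho)$. Expanding $[S,A]$ and using $z=R+\rho$, we can rewrite~\eqref{eq:D} as
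\[
DA=\partial_\theta A-[S,A]+\tfrac i2\,\omega(R,[R,A]).
\]
The first two terms are derivations, while
\[
\omega(R,[R,AB])=\omega(R,[R,A])B+A\,\omega(R,[R,B])+\omega([R,A],[R,B]).
\]
This proves (i). The kernel~\eqref{eq:kernel} is $\abs\lambda^n$ times a fixed function of $\abs\lambda^{1/2}(z,z')$. Hence $\partial_\theta P_\alpha=[S,P_\alpha]$, and (ii) follows because $[R,P_\alpha]=0$.

For (iii), let $\partial_0A=\partial_\theta A+\frac i2\omega(z,[z,A])$. Its kernel is
\[
e^{i\theta\omega(z,z')/2}\,\partial_\theta\bigl(e^{-i\theta\omega(z,z')/2}A_\theta(z,z')\bigr).
\]
When the condition $A_\theta\in\Mc_\theta$ is written in terms of the kernel in parentheses, it no longer involves $\theta$. Therefore $\partial_0A\in\Ac$, and $\tau(\partial_0A)=\frac d{d\theta}\tau(A)$ by~\eqref{eq:diag}. Moreover
\[
DA=\partial_0A-\tfrac i2\,\omega(\rho,[z,A])+\tfrac i2\,\omega([R,A],\rho)\in\Ac .
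\]
For $B\in\Ac$ we have $\tau([z_a,B])=0$ by~\eqref{eq:diag}. Also $\tau([\rho_a,B])=0$, since the integrand in~\eqref{eq:diag} is then a derivative of a $\Lambda$-periodic function. Thus $\tau([R_a,B])=0$. As $[R_b,A]\rho_a=[R_b,A\rho_a]$, the last term of $DA$ has trace zero. Finally, by~\eqref{eq:rho},
\[
\tau\bigl(\omega(\rho,[z,A])\bigr)=-\sum_{a,b}J_{ab}\,\tau([z_a,\rho_b]A)=-2in\,\tau(\lambda^{-1}A),
\]
which gives (iii).
\end{proof}

We write $f[x,x,y]$ for the second divided difference of $f$.

\begin{proposition}\label{prop:streda}
Let $A=Q^\pm AQ^\pm\in\Ac$ be self-adjoint, regarded as an operator on $\Ran Q^\pm$. Let $f\in C^2(\R)$, and let $\eta\ge0$ be a bounded Borel function such that $\abs{f[x,x,y]}\le\eta(x)+\eta(y)$. Then $\tau(f(A))$ is of class $C^1$ on $I$, and
\[
\Bigl|\frac d{d\theta}\tau(f(A))-\tau(f'(A)DA)-n\,\tau(\lambda^{-1}f(A))\Bigr|\le2n\max_a\norm{[R_a,A]}^2\,\tau(\eta(A)).
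\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:D}, $DQ^\pm=0$, and $DA$ and $A_a:=[R_a,A]$ act on $\Ran Q^\pm$. Left and right multiplication by $A$ are commuting self-adjoint operators on the completion of $Q^\pm\Mc_\theta Q^\pm$ in the norm $\norm\cdot_2$. Their joint spectral measure defines complex measures $\mu_{ab}$ on $\R^2$ such that
\[
\iint\phi(x)\psi(y)\,d\mu_{ab}=\tau\bigl(\phi(A)A_b\,\psi(A)A_a\bigr).
\]
Induction on Lemma~\ref{lem:D}~(i) gives
\[
D(A^l)=\sum_{r+r'=l-1}A^r(DA)A^{r'}+\frac i2\sum_{a,b}J_{ab}\sum_{r+r'+r''=l-2}A^rA_bA^{r'}A_aA^{r''}.
\]
By Lemma~\ref{lem:D}~(iii), every polynomial $f$ therefore satisfies
\[
\frac d{d\theta}\tau(f(A))=\tau(f'(A)DA)+n\,\tau(\lambda^{-1}f(A))+\frac i2\sum_{a,b}J_{ab}\iint f[x,x,y]\,d\mu_{ab}.
\]
The right-hand side is bounded, uniformly in $\theta$, by a multiple of the $C^2$ norm of $f$ on a compact interval containing all the spectra $\sigma(A_\theta)$. So the identity extends to $f\in C^2(\R)$ by approximation. By the Cauchy--Schwarz inequality for spectral measures,
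\[
\iint\eta(x)\,d\abs{\mu_{ab}}\le\norm{\eta(A)^{1/2}A_b}_2\norm{\eta(A)^{1/2}A_a^*}_2\le\norm{A_a}\norm{A_b}\,\tau(\eta(A)),
\]
and the same holds with $\eta(y)$. Since $\sum\abs{J_{ab}}=2n$, the estimate follows.
\end{proof}

We need two more lemmas. Since $m\neq0$, we have $\abs\lambda\asymp\abs m$ and $w_\alpha\asymp\abs m/(e_\alpha+E)$. The levels with $e_\alpha\le2E$ have $\abs m\le CE$, and for each $m$ the sum of their $d_\alpha$ is at most $CE^n$. Thus
\begin{equation}\label{eq:sums}
\sum_{e_\alpha\le2E}d_\alpha\le CE^{n+1},\qquad\sum_{e_\alpha\le2E}\frac{d_\alpha}{\abs m}\le CE^n\log E .
\end{equation}
The first lemma says that few states can cross the energy $E$ while $\theta$ runs through $I$.

\begin{lemma}\label{lem:count}
Let $\Sigma=\sum_{e_\alpha(0)<E}d_\alpha(0)$. Uniformly for $\theta\in I$ and $\abs s\le3\theta^2$,
\[
\nu(K-s)\le CE^{n+1},\qquad\nu(K-s)=\Sigma+o(E^n\log E).
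\]
\end{lemma}

\begin{proof}
Put $r_\alpha=\norm U+3\theta^2/w_\alpha$. Multiplying $K-s$ by $W^{-1}$ on both sides and using Lemma~\ref{lem:nu}, we get
\[
\sum_{e_\alpha<E-r_\alpha}d_\alpha\le\nu(K-s)\le\sum_{e_\alpha<E+r_\alpha}d_\alpha .
\]
As $r_\alpha\le C+C\theta^2(e_\alpha+E)/\abs m$, only levels with $e_\alpha\le2E$ occur in these sums, and the same is true of $\Sigma$. The first assertion follows from~\eqref{eq:sums}. For such levels $d_\alpha\le C\abs mE^{n-1}$ and
\[
\abs{d_\alpha(\theta)-d_\alpha(0)}\le C\theta_1\frac{d_\alpha}{\abs m},\qquad\abs{e_\alpha(\theta)-e_\alpha(0)}+r_\alpha\le C\Bigl(1+\frac{\theta_1E}{\abs m}\Bigr).
\]
Consequently
\[
\abs{\nu(K-s)-\Sigma}\le C\theta_1E^n\log E+CE^{n-1}\sum_{(m,q)\in\mathcal B}m,
\]
where $\mathcal B$ is the set of pairs of positive integers such that
\[
\abs{qm+\kappa m^2-E}\le C(1+\theta_1E/m).
\]
It remains to show that $\sum_{\mathcal B}m=o(E\log E)$.

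Suppose that $\kappa>0$. Then $m\le CE^{1/2}$ on $\mathcal B$, and each $m$ occurs with at most $C(1+\theta_1E/m^2)$ values of $q$. The sum is at most $C(E+\theta_1E\log E)$, as required.

Suppose that $\kappa=0$. Then $m\asymp E/q$ and $\abs{qm-E}\le C(1+\theta_1q)$ on $\mathcal B$. Fix $0<\epsilon<\beta$. Each $q$ occurs with a bounded number of values of $m$, so the pairs with $q\le E^\epsilon$ contribute at most $CE(1+\epsilon\log E)$, with $C$ independent of $\epsilon$. If $E^\epsilon\le L\le q<2L$, then the integer $qm\le 2E$ takes at most $C(1+\theta_1L)$ values, and each of them has at most $C_\epsilon E^{\epsilon/2}$ divisors. These pairs contribute at most
\[
C_\epsilon E^{\epsilon/2}(1+\theta_1L)\frac EL\le C_\epsilon E^{1-\epsilon/2}.
\]
There are $O(\log E)$ such dyadic ranges. Hence $\limsup_{E\to\infty}(E\log E)^{-1}\sum_{\mathcal B}m\le C\epsilon$, and $\epsilon$ is arbitrary.
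\end{proof}

\begin{lemma}\label{lem:est}
Let $\Xi=\sum_\alpha w_\alpha\abs{\partial_\theta e_\alpha}P_\alpha$ and $\mathsf p=\one_{(-\infty,2\theta^2]}(K)$. Then:
\begin{itemize}
\item[(i)] $\norm{[R_a,K]}\le CM^{-1}E^{-1/2}$ and $\norm{DK\mp\Xi}\le C/M$;
\item[(ii)] $0\le\Xi\le C$, and $(\Xi u,u)\ge c\norm u^2$ for $u\in\Ran\one_{[-2\theta^2,2\theta^2]}(K)$;
\item[(iii)] $\tau(\mathsf p)\le CE^{n+1}$ and $\tau(\abs\lambda^{-1}\mathsf p)\le CE^n\log E$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $K=K_0+WU^\pm W$, where $K_0=\sum b_\alpha P_\alpha$ and $b_\alpha=w_\alpha(e_\alpha-E)$. We have
\begin{equation}\label{eq:b}
b_\alpha\le-c\abs m\quad\text{if }e_\alpha\le E/2,\qquad b_\alpha\ge c\abs m\quad\text{if }e_\alpha\ge2E .
\end{equation}

(i) The operator $U^\pm$ is independent of $\theta$ and commutes with $z$. Moreover $DW=0$, $[R,W]=0$, and $\partial_\theta e_\alpha$ has the sign of $m$. So Lemma~\ref{lem:D} and~\eqref{eq:D} give
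\[
[R,K]=-W[\rho,U^\pm]W,\qquad DK=\pm\Xi-\tfrac i2\,W\omega([\rho,U^\pm],\rho)W .
\]
Let $W_m$ be the part of $W$ on the $m$-th summand. Since $w_\alpha\le\abs m/E$ and $w_\alpha q\abs\lambda\le C\abs m$,
\[
\norm{W_m}\le(\abs m/E)^{1/2},\qquad\norm{\Pi_aW_m}\le C\abs m^{1/2},\qquad\norm{\rho_aW_m}\le C\abs m^{-1/2}.
\]
The entry $(m,m')$ of $[\lambda^{-1}\Pi_a,U^\pm]$ vanishes unless $\abs m,\abs{m'}>M\ge\abs j$, where $j=m-m'$. In that case $\abs m\asymp\abs{m'}$, and by~\eqref{eq:ccr} the entry is
\[
-\frac{i}{\lambda'}V_{j,a}-\frac j{\lambda\lambda'}\Pi_aV_j .
\]
By~\eqref{eq:decay}, the entry $(m,m')$ of $W[\rho_a,U^\pm]$ therefore has norm at most
\[
C\jap j^{-2}\bigl(\abs m^{-1/2}E^{-1/2}+\abs m^{-3/2}\bigr).
\]
After multiplication on the right by $W_{m'}$, the norm is at most $C\jap j^{-2}(E^{-1}+M^{-1}E^{-1/2})$. After multiplication by $\rho_bW_{m'}$, it is at most $C\jap j^{-2}M^{-1}$. Summing over $j$ and using $M\le E^{1/2}$, we obtain (i).

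(ii) We have $\abs{\partial_\theta e_\alpha}=q+2\kappa\abs\lambda\asymp e_\alpha/\abs m$, so the eigenvalues of $\Xi$ are comparable to $e_\alpha/(e_\alpha+E)$. Thus $c(Q^\pm-Q_*)\le\Xi\le C$, where $Q_*$ collects the levels with $e_\alpha\le E/2$. For $u$ as in the statement,
\[
K_0Q_*u=Q_*(Ku-WU^\pm Wu).
\]
The operator $WU^\pm W$ has norm at most $C$, and its range lies in the summands with $\abs m>M$. By~\eqref{eq:b}, $\norm{Q_*u}\le C(\theta^2+M^{-1})\norm u\le\frac12\norm u$, which proves (ii).

(iii) By Lemma~\ref{lem:count}, $\tau(\mathsf p)\le\nu(K-3\theta^2)\le CE^{n+1}$. Next,
\[
\tau(\abs\lambda^{-1}\mathsf p)=\sum_\alpha\abs\lambda^{-1}\norm{P_\alpha\mathsf p}_2^2 .
\]
The levels with $e_\alpha\le2E$ contribute at most $CE^n\log E$, by~\eqref{eq:sums}. For the others we use the identity $P_\alpha\mathsf p\,(b_\alpha-K)=-P_\alpha WU^\pm W\mathsf p$. By~\eqref{eq:b}, $b_\alpha-K\ge c\abs m$ on $\Ran\mathsf p$. Hence
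\[
\norm{P_\alpha\mathsf p}_2^2\le\frac{Cw_\alpha}{m^2}\norm{P_\alpha U^\pm W\mathsf p}_2^2\le\frac CE\norm{P_\alpha U^\pm W\mathsf p}_2^2 ,
\]
and the sum of these terms is at most $CE^{-1}\tau(\mathsf p)\le CE^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Put $A=K/\delta$ and
\[
\Wc(\theta)=\tau\bigl(\jap A^{-2}\one_{[-E,E]}(A)\bigr).
\]
This function is bounded and Borel, being a decreasing limit of continuous functions. Let $f\in C^2(\R)$ be nonincreasing, zero on $[2E,\infty)$, constant on $(-\infty,-2E]$, and such that $\abs{f'(x)}+\abs{f''(x)}\le C\jap x^{-2}$. In particular $0\le f\le C$. Set
\[
\Psi_f(\theta)=\tau(f(A)),\qquad\Wc_f(\theta)=\tau(\abs{f'}(A)).
\]

We first bound the divided difference. Let $r=\min(\abs x,\abs y)$. If $r\le1$, or if $x$ and $y$ have the same sign, then the bound on $f''$ gives $\abs{f[x,x,y]}\le C\jap r^{-2}$. Otherwise $\abs{x-y}\ge2r\geq2$, and the same estimate follows from
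\[
\abs{f[x,x,y]}\le\frac{\abs{f'(x)}}{\abs{x-y}}+\frac{\abs{f(x)-f(y)}}{\abs{x-y}^2}.
\]
Furthermore $f[x,x,y]=0$ if $x,y>2E$. Proposition~\ref{prop:streda} thus applies with
\[
\eta(x)=C\jap x^{-2}\one_{[-E,E]}(x)+CE^{-2}\one_{(-\infty,2E]}(x).
\]

Observe that $\one_{(-\infty,2E]}(A)=\mathsf p$. By Lemma~\ref{lem:est}~(i) and $M\ge\theta^{-2}$,
\[
\norm{[R_a,A]}^2\le\frac{C}{\delta^2M^2E}=\frac{C}{\delta M^2\theta^2}\le\frac{C\theta^2}\delta=CE .
\]
Together with Lemma~\ref{lem:est}~(iii), this gives
\[
\max_a\norm{[R_a,A]}^2\,\tau(\eta(A))\le\frac{C\theta^2}\delta\Wc+CE^n,\qquad\abs{\tau(\lambda^{-1}f(A))}\le CE^n\log E .
\]
Next, $DA=\delta^{-1}(DK-2\theta^{-1}K)$, and $\abs K\le2\theta^2$ on the range of $f'(A)$. Therefore
\[
\tau(f'(A)DA)=\mp\delta^{-1}\tau\bigl(\abs{f'}(A)\,\Xi\bigr)+O(\theta\delta^{-1}\Wc_f),
\]
and $\tau(\abs{f'}(A)\Xi)\asymp\Wc_f$ by Lemma~\ref{lem:est}~(ii). For large $E$ we conclude that
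\begin{align}
\mp\Psi_f'&\ge c\,\delta^{-1}\Wc_f-C\theta^2\delta^{-1}\Wc-CE^n\log E,\label{eq:low}\\
\abs{\Psi_f'}&\le C\delta^{-1}\Wc_f+C\theta^2\delta^{-1}\Wc+CE^n\log E.\label{eq:up}
\end{align}

Fix $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$, and take first
\[
f(x)=\int_x^\infty\psi(y/E)\jap y^{-2}\,dy .
\]
Then $\Wc_f\ge\Wc$, so the second term on the right of~\eqref{eq:low} is absorbed by the first. Moreover
\[
\Psi_f(\theta)=\int\nu(K-\delta y)\,\psi(y/E)\jap y^{-2}\,dy ,
\]
and $\abs{\delta y}\le2\theta^2$ on the support of the integrand. Lemma~\ref{lem:count} shows that $\Psi_f(\theta_1)-\Psi_f(\theta_0)=o(E^n\log E)$. Integrating~\eqref{eq:low} over $I$, whose length tends to zero, we find
\begin{equation}\label{eq:wegner}
\int_I\delta^{-1}\Wc\,d\theta=o(E^n\log E).
\end{equation}

Now take for $f$ a fixed smooth nonincreasing function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Set $\Gc^\pm=\Psi_f$ and $\Ec^\pm=2\Wc$. For $\abs s\le1$ we have $\abs{\one_{(-\infty,-s)}-f}\le\one_{[-1,1]}$, which gives the first assertion. Since now $\Wc_f\le C\Wc$, the second follows from~\eqref{eq:up} and~\eqref{eq:wegner}.
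\end{proof}

\section{Finiteness of the number of gaps}\label{sec:main}
We come to the main result.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $\kappa\ge0$. Let $\Gamma$ be a lattice in $G$ and let $V$ be a smooth real $\Gamma$-periodic function. Then there is $E_0\in\R$ such that
\[
[E_0,\infty)\subseteq\sigma(\Lc+V),
\]
and $\R\setminus\sigma(\Lc+V)$ has finitely many connected components.
\end{theorem}

What is still missing is the size of the teeth of $\Sc$. We use the variable $x=E/\theta$, which runs through $I^*=[E^{1+\beta},E^{1+2\beta}]$ and satisfies $\abs{dx}=\delta^{-1}\abs{d\theta}$.

\begin{lemma}\label{lem:tooth}
Let $E$ be large and let $q=2k+n$ be such that $[q-1,q+1]\subseteq I^*$. Let $\theta'=E/x'$ and $\theta''=E/x''$, where
\[
x'\in\bigl[q-\tfrac12,q-\tfrac14\bigr],\qquad x''\in\bigl[q+\tfrac14,q+\tfrac12\bigr].
\]
Then $\Sc(E-\theta''^2,\theta'')-\Sc(E+\theta'^2,\theta')\ge cE^n/q$.
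\end{lemma}

\begin{proof}
The level $(0,l)$ is counted in $\Sc(E\pm\theta^2,\theta)$ exactly when $2l+n<x-(\kappa\mp1)\theta$, and $(\kappa+1)\theta<\frac14$. So the levels counted at $\theta'$ are those with $l\le k-1$, and at $\theta''$ those with $l\le k$. By~\eqref{eq:dim},
\[
\Sc(E+\theta'^2,\theta')=\Bigl(\frac E{2\pi x'}\Bigr)^n\binom{k+n-1}{n},\qquad
\Sc(E-\theta''^2,\theta'')=\Bigl(\frac E{2\pi x''}\Bigr)^n\binom{k+n}{n}.
\]
The first quantity is comparable to $E^n$. Since $q$ is large, the ratio of the second to the first is
\[
\Bigl(\frac{x'}{x''}\Bigr)^n\Bigl(1+\frac nk\Bigr)\ge\Bigl(1-\frac1q\Bigr)^n\Bigl(1+\frac{2n}q\Bigr)\ge1+\frac n{2q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $E$ is large and $E\notin\sigma(H)$. Put
\[
\Gc=\Gc^++\Gc^-,\qquad\Ec=\Ec^++\Ec^-+\theta_0E^{n-1}.
\]
By Theorem~\ref{thm:const}, Proposition~\ref{prop:dec} and Theorem~\ref{thm:var}, almost every $\theta\in I$ satisfies
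\begin{equation}\label{eq:sandwich}
\Sc(E-\theta^2,\theta)+\Gc(\theta)-\Ec(\theta)\le\Nc_E\le\Sc(E+\theta^2,\theta)+\Gc(\theta)+\Ec(\theta).
\end{equation}
Since $\theta_0E^{n-1}\abs{I^*}\le E^n$, Theorem~\ref{thm:var} also gives
\begin{equation}\label{eq:budget}
\int_I\abs{\Gc'}\,d\theta+\int_{I^*}\Ec(E/x)\,dx=o(E^n\log E).
\end{equation}

Let $q$ be as in Lemma~\ref{lem:tooth}. Each of the two intervals in that lemma has length $\frac14$. We can therefore choose $x'$ and $x''$ in them so that~\eqref{eq:sandwich} holds at $\theta'$ and $\theta''$, and
\[
\Ec(\theta')+\Ec(\theta'')\le4\int_{q-1}^{q+1}\Ec(E/x)\,dx .
\]
Combining the left inequality of~\eqref{eq:sandwich} at $\theta''$ with the right one at $\theta'$, we obtain
\[
\frac{cE^n}q\le\int_{E/(q+1)}^{E/(q-1)}\abs{\Gc'}\,d\theta+4\int_{q-1}^{q+1}\Ec(E/x)\,dx .
\]
Now sum over $q$. The intervals $[q-1,q+1]$ have disjoint interiors, so the sum of the right-hand sides is $o(E^n\log E)$ by~\eqref{eq:budget}. On the other hand $\sum1/q=\frac\beta2\log E+O(1)$. This is impossible for $E$ beyond some $E_0$, and hence $[E_0,\infty)\subseteq\sigma(H)$.

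Finally, let $E<E'$ lie in different components of $\R\setminus\sigma(H)$. Then $\one_{(E,E')}(H)\ne0$, so $\one_{(E,E')}(H_\theta)\ne0$ on a set of $\theta$ of positive measure. As $\tau$ is faithful, $\Nc_E<\Nc_{E'}$. These numbers are nonnegative, belong to $\abs F^{-1}\Z$, and are at most
\[
\sup_{1/4\le\theta\le1/2}\nu(\Lc_\theta-\norm V_\infty-E_0)<\infty .
\]
Thus there are only finitely many components.
\end{proof}

\begin{remark}
For $n\ge2$, a general left-invariant metric has Landau levels $\abs\lambda\sum_i(2k_i+1)a_i$ with possibly different $a_i>0$. Lemma~\ref{lem:tooth} uses the large multiplicities that occur when the $a_i$ are equal, and we make no claim about the other metrics. For $n=1$ no such restriction arises.
\end{remark}

\begin{corollary}
The spectrum of each of the following operators contains a half-line and has finitely many gaps:
\begin{itemize}
\item[(i)] $-\Delta+V$ on the three-dimensional Heisenberg group, where $\Delta$ is the Laplacian of any left-invariant Riemannian or sub-Riemannian metric and $V$ is smooth, real and periodic under any lattice;
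\item[(ii)] the lift of $-\Delta+V$ to the universal cover of a closed three-manifold with a Riemannian metric modelled on $\mathrm{Nil}$, for any smooth real function $V$ on the manifold.
\end{itemize}
\end{corollary}

\begin{proof}
In (i) we can write $\Delta=Y_1^2+Y_2^2+Y_3^2$, where $Y_1,Y_2$ generate the Lie algebra and $Y_3$ is central, possibly zero. The automorphism which sends $Y_1,Y_2$ to $X_1,X_2$ maps lattices to lattices and turns $-\Delta$ into $\Lc$, for some $\kappa\ge0$. So Theorem~\ref{thm:main} applies. In (ii), the deck transformations which are left translations form a lattice in $G$, by Auslander's theorem~\cite{Au}, and we are in case (i).
\end{proof}

\end{document}
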